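\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\IR}{\mathbb{R}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\f}{\mathrm{f}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
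\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ch}{ch}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Rough elliptic systems with Triebel--Lizorkin data]{The exact range of well-posedness for rough elliptic systems with Triebel--Lizorkin data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every elliptic system on the upper half-space with bounded, measurable, transversally independent coefficients, we give a necessary and sufficient condition for compatible well-posedness of the inhomogeneous Dirichlet and Neumann problems with Besov or Triebel--Lizorkin data of fractional smoothness. The condition is the same for both scales and does not involve the micro-local parameter $q$. The reason is a homogenization theorem without structural assumptions: outside a Carleson family of cubes, every elliptic matrix is close to a constant one in the sense of H-convergence. We also characterize $\dot\F^\beta_{p,q}$, including $p=\infty$, by the semigroups of rough elliptic systems. Independence of $q$ fails if the coefficients depend on the transversal variable.
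\end{abstract}
\maketitle

\section{Introduction}

In \cite{ABH} and \cite{H}, the spaces $\T^{p,q,r}_\beta$ and $\Z^{p,q,r}_\beta$ on $\IR^{d+1}_+=(0,\infty)\times\IR^d$ were identified as extension spaces for the homogeneous Triebel--Lizorkin and Besov scales. If $\beta<0$, $0<p,q,r\le\infty$ and $\Phi$ is a Schwartz function with non-zero integral, then
\begin{align}\label{eq:char}
\|f\|_{\dot\F^\beta_{p,q}}\simeq\|\Phi_t*f\|_{\T^{p,q,r}_\beta},\qquad
\|f\|_{\dot\B^\beta_{p,q}}\simeq\|\Phi_t*f\|_{\Z^{p,q,r}_\beta},
\end{align}
see \cite[Thm.~2.2, 2.4]{ABH} and \cite[Thm.~2.5]{H}. The Whitney averages in these norms come from equations with bounded measurable coefficients. For applications, one needs to know when the convolution can be replaced by the solution of such an equation.

For elliptic equations with $t$-independent coefficients, this question is treated in three monographs. Barton and Mayboroda \cite{BM} consider $\dot\B^s_{p,p}$-data under the De Giorgi--Nash--Moser condition and derive a hexagon of exponents from solvability at an endpoint $s\in\{0,1\}$. Amenta and Auscher \cite{AA} treat systems with data in $\dot\B^s_{p,p}$ or $\dot\F^s_{p,2}$. Inside a region determined by a first-order operator, they reduce well-posedness to the invertibility of a boundary map. Auscher and Egert \cite{AE} obtain explicit regions for systems in block form. Endpoint solvability is not always available: the $\L^p$ Neumann problem can fail for all $1<p<\infty$, even for real equations \cite{Mou}. Recent estimates in spaces with Whitney averages, with applications to rough equations, can be found in \cite{AB,AHLR}.

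Two questions remain. What is the exact range of exponents for a given operator, and how does it depend on $q$? Real interpolation leads from Triebel--Lizorkin to Besov spaces, but not back. Arguments based on the Fefferman--Stein inequality restrict $q$ in the same way as $p$, and for the Haar system such restrictions are known to be necessary \cite{SU}. We answer both questions.

\subsection{Tent spaces and rough coefficients}

Let $\cM_\lambda$, $0<\lambda\le1$, be the class of measurable real coefficient matrices of $N\times N$ systems such that, almost everywhere and for all $\xi$,
\begin{align}\label{eq:ell}
A\xi\cdot\xi\ge\lambda\max\{|\xi|^2,|A\xi|^2\}.
\end{align}
Every bounded and pointwise uniformly elliptic matrix belongs to one of these classes, and so does its transpose $A^*$. Complex systems are included by separating real and imaginary parts.

\subsubsection{Boundary value problems}
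We abbreviate
\[
\T^{p,q}(s)\coloneqq\T^{p,q,2}_{s-1},\qquad \Z^{p,q}(s)\coloneqq\Z^{p,q,2}_{s-1},\qquad \sigma_p\coloneqq d\Big(\frac1p-1\Big)_+.
\]
Put $\sigma(X)=\max\{\sigma_p,\sigma_q\}$ if $X=\T^{p,q}(s)$ and $\sigma(X)=\sigma_p$ if $X=\Z^{p,q}(s)$. We call $X$ \emph{admissible} if $\sigma(X)<s<1$. This is the usual threshold in the theory of these scales, and for $p,q\ge1$ it just means $0<s<1$. Elements of admissible spaces are integrable on bounded sets, see \eqref{eq:L1}.

Given $F\in X$, we look for $u$ with $\nabla u\in X$ that solves one of the problems
\begin{align}
\iint A\nabla u\cdot\nabla\varphi&=\iint F\cdot\nabla\varphi\quad(\varphi\in\cC),\qquad u|_{t=0}=f,\tag{D}\\
\iint A\nabla u\cdot\nabla\varphi&=\iint F\cdot\nabla\varphi+\langle g,\varphi|_{t=0}\rangle\quad(\varphi\in\cC).\tag{N}
\end{align}
Here, $\cC$ consists of the smooth functions with compact support in the open half-space for (D), and in the closed half-space for (N). The data $\nabla f$ and $g$ belong to $\dot\F^{s-1}_{p,q}$ if $X=\T^{p,q}(s)$, and to $\dot\B^{s-1}_{p,q}$ if $X=\Z^{p,q}(s)$. We say that the problem is \emph{well-posed in $X$} if
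\begin{itemize}
\item for all data there is a solution, and its gradient is unique,
\item $\|\nabla u\|_X$ is controlled by the norms of the data,
\item $u$ is the Lax--Milgram solution whenever the data also belong to the spaces with $p=q=2$ and $s=\frac12$.
\end{itemize}
Thus, our notion includes a source term and compatibility. In the setting of \cite{BM}, the problems with and without source term are equivalent.

The range will be described by one function of $p$. For a dyadic cube $P\subset\IR^d$, let $P^\sharp$ be the interior of $(0,2\ell(P))\times3P$, and let $\ch_k(P)$ be the set of its dyadic subcubes of side length $2^{-k}\ell(P)$.

\begin{definition}
A function $u\in\W^{1,2}(P^\sharp)$ is a \emph{null solution at $P$} if $\Div A\nabla u=0$ in $P^\sharp$, with zero Dirichlet, respectively Neumann, data on $\{t=0\}$. Put
\[
e_u(Q)\coloneqq\Big(\fint_{Q^\sharp}|\nabla u|^2\Big)^{\frac12}.
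\]
For $0<p\le\infty$, let $\tau(p)$ be the infimum of all $\gamma\ge0$ such that
\begin{align}\label{eq:tau}
\Big(2^{-kd}\sum_{Q\in\ch_k(P)}e_u(Q)^p\Big)^{\frac1p}\lesssim2^{k\gamma}e_u(P)
\end{align}
uniformly in $k\ge0$, $P$ and null solutions $u$ at $P$. The same quantity for $A^*$ is denoted by $\tau^*(p)$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $A\in\cM_\lambda$ be $t$-independent and consider either \textup{(D)} or \textup{(N)}. For $0<p\le\infty$ and $\sigma_p<s<1$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The problem is well-posed in one admissible space $\T^{p,q}(s)$ or $\Z^{p,q}(s)$.
\item The problem is well-posed in all admissible spaces $\T^{p,q}(s)$ and $\Z^{p,q}(s)$, $0<q\le\infty$.
\item We have
\begin{align}\label{eq:range}
\tau^*(p')+\sigma_p<s<1-\tau(p).
\end{align}
\end{enumerate}
For the $\Z$-spaces alone, the equivalence also holds if $A$ depends on $t$.
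\end{theorem}

No De Giorgi--Nash--Moser condition, endpoint solvability or a priori region of exponents is assumed. Any well-posedness result of the above kind in $\dot\B^s_{p,p}$ transfers to the Hardy--Sobolev space $\dot\F^s_{p,2}$ and to all other admissible $\dot\F^s_{p,q}$. Characterizations through local solutions go back to Shen's work on $\L^p$ problems \cite{Shen}. The endpoints $s\in\{0,1\}$ are not covered here. We record some explicit consequences.

\begin{corollary}\label{cor:explicit}
In Theorem~\ref{thm:main}, the set of pairs $(\frac1p,s)$ with \eqref{eq:range} is convex, relatively open, and contains $(\frac12,\frac12)$. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $A$ has block form, it contains all pairs with $d(\frac1p-\frac12)_+<s<1-d(\frac12-\frac1p)_+$.
\item For a real scalar equation and \textup{(D)}, it contains the diagonal $0<s=\frac1p<1$. In this case $\tau$ is obtained by replacing $e_u(Q)/e_u(P)$ in \eqref{eq:tau} with $2^{kd}\omega_P^*(Q)$, where $\omega^*_P$ is the elliptic measure of $A^*$ with pole at height $4\ell(P)$ above the center of $P$.
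\end{enumerate}
\end{corollary}

In particular, every $t$-independent system is well-posed in $\T^{2,q}(\frac12)$ for all $1\le q\le\infty$. This is false without $t$-independence.

\begin{proposition}\label{prop:counter}
Let $1<q<\infty$, $q\ne2$. There is a real symmetric, $t$-dependent elliptic matrix on $\IR^2_+$ for which \textup{(D)} is not well-posed in $\T^{2,q}(\frac12)$.
\end{proposition}

\subsubsection{Semigroup characterizations}
The Gauss--Weierstrass characterization \cite[Prop.~2.7]{H} has the following counterpart for rough operators. Here we prove sufficiency of the condition only.

\begin{theorem}\label{thm:GW}
Let $L=-\Div a\nabla$ on $\IR^d$ with $a\in\cM_\lambda$, and let $\tau^*$ be associated with \textup{(N)} for $A=\operatorname{diag}(1,a)$. If $0<p,q\le\infty$ and $\max\{\tau^*(p')+\sigma_p,\sigma_q\}-1<\beta<0$, then
\[
\|f\|_{\dot\F^\beta_{p,q}}\simeq\|e^{-t^2L}f\|_{\T^{p,q,2}_\beta}\qquad(f\in\L^2).
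\]
In particular, this holds for every $L$ if $2\le p\le\infty$, $1\le q\le\infty$ and $-1<\beta<0$.
\end{theorem}

\subsubsection{Homogenization}
Independence of $q$ is a consequence of a general fact about elliptic matrices on $\IR^n$. Fix an open cube $U\subset\IR^n$. A sequence $B_j\in\cM_\lambda$ on $U$ \emph{H-converges} to $B$ if the following holds for all open $U'\subset U$: whenever $u_j\rightharpoonup u$ in $\W^{1,2}(U')$ and $\Div B_j\nabla u_j$ does not depend on $j$, then $B_j\nabla u_j\rightharpoonup B\nabla u$ in $\L^2(U')$. For a cube $R$, let $A_R$ be the matrix $A|_R$, translated and dilated to $U$.

\begin{theorem}\label{thm:hom}
Let $\cK\subset\cM_\lambda$ be a set of matrices on $U$ in which no sequence H-converges to a constant matrix. Then there is $C=C(n,N,\lambda,\cK)$ such that, for every cube $P\subset\IR^n$ and every $A\in\cM_\lambda$ on $P$,
\[
\sum_{R\,:\,A_R\in\cK}|R|\le C|P|,
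\]
where $R$ runs over the dyadic subcubes of $P$.
\end{theorem}

In words, every elliptic operator is almost homogenized at most locations and scales. No periodicity or stationarity is assumed. The analogous statement for closeness in $\L^2$ is false, as rapidly oscillating coefficients show.

\subsection{Roadmap and methods}

\subsubsection*{Homogenization}
Section~\ref{sec:hom} contains the proof of Theorem~\ref{thm:hom}. Its formulation is modeled on the weak geometric lemma of David and Semmes \cite{DS}. The proof combines the compactness theorem of Murat and Tartar \cite{MT} with the stopping time and the decomposition into directions from the solution of the Kato problem \cite{AHLMT}. For stationary random coefficients, good scales are found through subadditive quantities \cite{AKM}. The compactness method of Avellaneda and Lin \cite{AL} then shows that null solutions are almost Lipschitz until they meet an exceptional cube.

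\subsubsection*{Estimates in tent spaces}
In Section~\ref{sec:tent}, we use the discrete characterizations of \cite{H} and treat null solutions as molecules. Before the first exceptional cube, they behave like the smooth molecules of Frazier and Jawerth \cite{FJ}. The remaining contributions are indexed by a Carleson family, on which all values of $q$ give the same norm. Necessity of \eqref{eq:range} follows from a perturbation argument in the spirit of Shneiberg's lemma, a localization, and a continuity method.

\subsubsection*{Applications}
Section~\ref{sec:app} completes the proofs of the remaining results.

\subsection{Notation}
We write $\square$ for the half-open dyadic cubes in $\IR^d$ and $\square_j$ for those of side length $2^j$. The Whitney and Carleson boxes of $Q$ are $\bar Q=(\frac{\ell(Q)}2,\ell(Q)]\times Q$ and $\widehat Q=(0,\ell(Q)]\times Q$. We put
\[
F_Q\coloneqq\Big(\fint_{\bar Q}|F|^2\Big)^{\frac12},\qquad D(Q,R)\coloneqq\ell(Q)+\ell(R)+\dist(Q,R).
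\]
A family $\cB\subset\square$ is a \emph{Carleson family} if $\sum_{Q\in\cB,\,Q\subset P}|Q|\lesssim|P|$ for all $P\in\square$. We denote by $p'$ the conjugate exponent, with $p'=\infty$ for $p\le1$, and by $\L^2_c$ the $\L^2$-functions with compact support in the open half-space. Infinite exponents are interpreted as usual.

\section{Homogenization at most scales}\label{sec:hom}

In this section, we prove Theorem~\ref{thm:hom} and deduce boundary regularity away from a Carleson family. We start with the compactness theorem from \cite{MT}. Since it is usually stated for equations, we recall the argument.

\begin{lemma}\label{lem:compact}
Every sequence $B_j\in\cM_\lambda$ on $U$ has a subsequence that H-converges to some $B\in\cM_\lambda$.
\end{lemma}

\begin{proof}
Extend $B_j$ by the identity to $3U$. The operators $T_j=(-\Div B_j\nabla)^{-1}\colon\W^{-1,2}(3U)\to\W^{1,2}_0(3U)$ are uniformly bounded and coercive. A subsequence converges in the weak operator topology to a coercive, hence invertible, operator $T$. Let $\eta\in\mathrm C_c^\infty(3U)$ equal $1$ on $U$ and put $w_j^\xi=T_jT^{-1}(\eta(x)\xi x)$. Then $\nabla w^\xi_j\rightharpoonup\xi$ on $U$. After a further extraction, $B_j\nabla w_j^\xi\rightharpoonup B\xi$ in $\L^2(U)$ for all $\xi$ and some matrix function $B$.

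Let $u_j$ be as in the definition of H-convergence and let $J$ be a weak cluster point of $B_j\nabla u_j$. The div-curl lemma for $u_j-w_j^\xi$, together with \eqref{eq:ell} and lower semicontinuity, gives
\[
(J-B\xi)\cdot(\nabla u-\xi)\ge\lambda\max\{|\nabla u-\xi|^2,|J-B\xi|^2\}
\]
almost everywhere, simultaneously for all $\xi$. The choice $u_j=0$ shows $B\in\cM_\lambda$, and $\xi=\nabla u(x)$ shows $J=B\nabla u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Let $\Delta_{R'}$ be the dyadic martingale difference on $R'$ and set
\[
\osc_R(\Psi)^2\coloneqq\frac1{|R|}\sum_{R'\subset R}\frac{\ell(R')}{\ell(R)}\|\Delta_{R'}\Psi\|_2^2,
\]
where $R'$ runs over the dyadic subcubes of $R$. This quantity is scale invariant, weakly lower semicontinuous on $\L^2(R)$, and vanishes only on constants. By orthogonality,
\begin{align}\label{eq:bessel}
\sum_{R\subset P}|R|\osc_R(\Psi)^2\le2\|\Psi\|^2_{\L^2(P)}.
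\end{align}
Put $\kappa=8\lambda^{-8}$.

\medskip\noindent\textbf{Step 1: A direction for each matrix in $\cK$.}
We claim that there are $\delta>0$ and unit vectors $\nu(B)$, $B\in\cK$, such that every solution of $\Div B\nabla w=0$ in $U$ satisfies
\begin{align}\label{eq:direction}
\fint_U|\nabla w|^2\le\kappa,\quad\nu(B)\cdot\fint_U\nabla w\ge\frac14
\quad\Longrightarrow\quad\osc_U(\nabla w,B\nabla w)\ge\delta.
\end{align}
Otherwise, there are $B_j\in\cK$ for which \eqref{eq:direction} with $\delta=1/j$ fails for every unit vector. By Lemma~\ref{lem:compact}, we may assume that $B_j$ H-converges to some $B$, which is not constant. Hence, $V=\{\xi:B\xi\text{ is constant}\}$ is a proper subspace. Choose a unit vector $\nu\perp V$ and solutions $w_j$ of mean zero that violate \eqref{eq:direction} for this $\nu$. Along a subsequence, $(\nabla w_j,B_j\nabla w_j)\rightharpoonup(\nabla w,B\nabla w)$, and this pair has oscillation zero. So $\nabla w$ is a constant vector in $V$. This contradicts $\nu\cdot\fint_U\nabla w\ge\frac14$.

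\medskip\noindent\textbf{Step 2: The stopping time.}
By compactness of the sphere, it suffices to fix a unit vector $\nu$ and to treat the family $\cF$ of all $R$ with $A_R\in\cK$ and $|\nu(A_R)-\nu|\le\frac1{4\sqrt\kappa}$. Solve $\Div A\nabla w=0$ in $P$ with $w-\nu x\in\W^{1,2}_0(P)$. Then
\[
\fint_P\nabla w=\nu,\qquad\fint_P|\nabla w|^2\le\lambda^{-4}.
\]
Stop at the maximal dyadic cubes $R\subset P$ for which $\nu\cdot\fint_R\nabla w<\frac12$ or $\fint_R|\nabla w|^2>\kappa$. If $E$ is the union of those of the first type, then
\[
|P|=\int_P\nu\cdot\nabla w\le\frac12|P|+\lambda^{-2}|P|^{\frac12}|P\setminus E|^{\frac12},
\]
so $|P\setminus E|\ge\frac{\lambda^4}4|P|$. Those of the second type have total measure at most $\frac{\lambda^4}8|P|$. Therefore, the stopping cubes cover at most $(1-\frac{\lambda^4}8)|P|$.

If $R\in\cF$ is not contained in a stopping cube, then \eqref{eq:direction} applies to $w|_R$ after rescaling. By \eqref{eq:bessel}, these cubes satisfy $\sum|R|\lesssim\delta^{-2}|P|$. We repeat the construction in each stopping cube and sum a geometric series.
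\end{proof}

\begin{proposition}\label{prop:reg}
Let $A\in\cM_\lambda$ be $t$-independent and $\varepsilon>0$. There is a Carleson family $\cB\subset\square$ such that
\begin{align}\label{eq:reg}
e_u(Q)\lesssim\Big(\frac{\ell(P)}{\ell(Q)}\Big)^\varepsilon e_u(P)
\end{align}
whenever $u$ is a null solution at $P$, $Q\subset P$, and no $R\in\cB$ satisfies $Q\subsetneq R\subset P$. All constants depend only on $d,N,\lambda,\varepsilon$.
\end{proposition}

\begin{proof}
Let $P_0=[0,1)^d$ and $U=(-1,2)^{d+1}$, so that $P_0^\sharp=U\cap\{t>0\}$.

\medskip\noindent\textbf{Step 1: The exceptional matrices.}
Let $u$ be a null solution at $P_0$ for some $B\in\cM_\lambda$, and let $Q\in\ch_k(P_0)$ with $k\ge2$. Caccioppoli's inequality gives
\begin{align}\label{eq:cacc}
e_u(Q)\le\frac{C}{\ell(Q)}\Big(\fint_{(0,3\ell(Q))\times5Q}|u-c|^2\Big)^{\frac12},
\end{align}
with $c=0$ for (D) and any $c$ for (N). If $B$ is constant, then $|\nabla u|\lesssim e_u(P_0)$ on $(0,1)\times2P_0$, by tangential difference quotients and the equation. In that case the right-hand side of \eqref{eq:cacc} is at most $C_1e_u(P_0)$ for a suitable $c$, where $C_1=C_1(d,N,\lambda)$.

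Fix $k\ge2$ with $2^{k\varepsilon}>C_1$. Let $\cK$ be the set of all $B\in\cM_\lambda$ on $U$ that have a null solution with $e_u(Q)>2^{k\varepsilon}e_u(P_0)$ for some $Q\in\ch_k(P_0)$. Suppose that $B_j\in\cK$ H-converges to a constant $B$. Normalize the corresponding solutions by $e_{u_j}(P_0)=1$, and by mean zero in the case (N). Along a subsequence, the cube $Q$ is fixed and $u_j\to u$ weakly in $\W^{1,2}(P_0^\sharp)$ and strongly in $\L^2(P_0^\sharp)$. Moreover, $B_j\nabla u_j\rightharpoonup B\nabla u$ in $\L^2(P^\sharp_0)$, so $u$ is a null solution for $B$ with $e_u(P_0)\le1$. Now \eqref{eq:cacc} yields $\limsup e_{u_j}(Q)\le C_1$, a contradiction. Thus, Theorem~\ref{thm:hom} applies to $\cK$.

\medskip\noindent\textbf{Step 2: The exceptional cubes.}
Regard $A$ as a matrix on $\IR^{d+1}$. Let $\cB$ consist of all $Q$ such that $A_{3(I\times Q)}\in\cK$, where $I$ is a dyadic interval of length $\ell(Q)$. By $t$-independence, the choice of $I$ is irrelevant. The triples of dyadic cubes in $\IR^{d+1}$ form $3^{d+1}$ dyadic lattices \cite[Thm.~3.1]{LN}. We apply Theorem~\ref{thm:hom} to the maximal cubes of each lattice inside $3([0,\ell(P))\times P)$ and obtain
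\[
\ell(P)\sum_{Q\in\cB,\,Q\subset P}|Q|=\sum_{Q\in\cB,\,Q\subset P}\ \sum_{I\subset[0,\ell(P))}|I\times Q|\lesssim\ell(P)|P|.
\]
So $\cB$ is a Carleson family. For $R\notin\cB$ and $Q\in\ch_k(R)$, null solutions at $R$ satisfy $e_u(Q)\le2^{k\varepsilon}e_u(R)$. Iterating this in steps of $k$ generations gives \eqref{eq:reg}, as the last incomplete step only costs a constant.
\end{proof}

\section{Estimates in tent spaces}\label{sec:tent}

In this section, we determine the admissible spaces on which the solution operator is bounded. We will use that, by H\"older's inequality, $\tau$ is a convex function of $\frac1p$ with
\begin{align}\label{eq:lip}
\tau(p)\le\tau(\tilde p)\le\tau(p)+d\Big(\frac1p-\frac1{\tilde p}\Big)\quad(p<\tilde p),\qquad\tau(2)\le\frac12.
\end{align}
The last bound follows from the bounded overlap of the boxes $Q^\sharp$ of one generation.

\subsection{Discrete descriptions}
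For non-negative sequences $c=(c_Q)_{Q\in\square}$, put $c^*=\sup_Qc_Q\one_Q$ and
\begin{gather*}
\|c\|_{\f_{p,q}}=\Big\|\Big(\sum_Qc_Q^q\one_Q\Big)^{\frac1q}\Big\|_p\quad(p<\infty),\qquad
\|c\|_{\f_{\infty,q}}=\sup_P\Big(\sum_{Q\subset P}\frac{|Q|}{|P|}c_Q^q\Big)^{\frac1q},\\
\|c\|_{\mathrm b_{p,q}}=\Big(\sum_j\Big\|\sum_{Q\in\square_j}c_Q\one_Q\Big\|_p^q\Big)^{\frac1q}.
\end{gather*}
By \cite[Prop.~3.13, 3.14]{H} and \cite{ABH}, the quasi-norm of $F$ in $\T^{p,q}(s)$ or $\Z^{p,q}(s)$ is equivalent to that of $(\ell(Q)^{1-s}F_Q)_Q$ in $\f_{p,q}$ or $\mathrm b_{p,q}$, respectively. From now on, we use these discrete quasi-norms. They are lower semicontinuous under weak convergence in $\L^2_{\mathrm{loc}}$. Furthermore, $\T^{p,p}(s)=\Z^{p,p}(s)$ and $\Z^{2,2}(\frac12)=\L^2$.

On functions supported in one \emph{layer} $(2^{j-1},2^j]\times\IR^d$, all quasi-norms with the same $p$ and $s$ coincide. Consequently, every admissible space satisfies
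\begin{align}\label{eq:emb}
X\hookrightarrow\Z^{p,\infty}(s)\hookrightarrow\Z^{p_1,\infty}(s_1),\qquad p_1\coloneqq\max\{p,1\},\quad s_1\coloneqq s-\sigma_p>0.
\end{align}
H\"older's inequality on each layer then gives, for $P\in\square$ and $0<\delta\le\ell(P)$,
\begin{align}\label{eq:L1}
\int_0^\delta\int_P|F|\lesssim\delta^{s_1}|P|^{1-\frac1{p_1}}\|F\|_X.
\end{align}

The first of the next two lemmata is the theorem on almost diagonal matrices, in our normalization. See \cite[Thm.~3.3 and Sec.~5]{FJ} for $\f_{p,q}$. For $\mathrm b_{p,q}$, it follows from Young's inequality.

\begin{lemma}\label{lem:ad}
Suppose that, for some $a>0$ and $b>\sigma(X)$,
\[
0\le m_{QR}\lesssim\Big(\frac{\ell(Q)}{D(Q,R)}\Big)^a\Big(\frac{\ell(R)}{D(Q,R)}\Big)^{d+b}.
\]
Then $c\mapsto(\sum_Rm_{QR}c_R)_Q$ is bounded on the sequence space of $X$.
\end{lemma}

We call such matrices \emph{almost diagonal}.

\begin{lemma}\label{lem:sparse}
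Let $\cB$ be a Carleson family, $0<p<\tilde p<\infty$ and $0<q\le\infty$. For $S\in\cB$, let $h_S\ge0$ be supported in $S$ and put $c_S=(\fint_Sh_S^{\tilde p})^{1/\tilde p}$. Then
\[
\Big\|\Big(\sum_{S\in\cB}h_S^q\Big)^{\frac1q}\Big\|_p\lesssim\|c^*\|_p.
\]
\end{lemma}

\begin{proof}
We may assume $q\le p$ and, after taking powers, $q=1\le p$. Let $0\le g\in\L^{p'}$ and let $M$ be the maximal operator. By the inequalities of H\"older and Carleson,
\[
\sum_S\int h_Sg\le\sum_S|S|c_S\Big(\fint_Sg^{\tilde p'}\Big)^{\frac1{\tilde p'}}\lesssim\int c^*M(g^{\tilde p'})^{\frac1{\tilde p'}}\lesssim\|c^*\|_p\|g\|_{p'},
\]
because $\tilde p'<p'$.
\end{proof}

\subsection{Null solutions as molecules}
Given null solutions $u_P$ at $P$ with $e_{u_P}(P)\le1$, define
\begin{align*}
(\cS c)_Q&\coloneqq\sum_{P\supset Q}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{1-s}e_{u_P}(Q)\,c_P,&
(\cR c)_P&\coloneqq\sup_v\sum_{Q\subset P}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{d+s}e_v(Q)\,c_Q.
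\end{align*}
The supremum is taken over all null solutions $v$ for $A^*$ at $P$ with $e_v(P)\le1$.

\begin{proposition}\label{prop:mol}
Let $X=\T^{p,q}(s)$ be admissible. Assume that $A$ is $t$-independent or that $q=p$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\tau(p)<1-s$, then $\cS$ is bounded on $\f_{p,q}$, uniformly in the choice of the $u_P$.
\item If $\tau^*(p')+\sigma_p<s$, then $\cR$ is bounded on $\f_{p,q}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: We show (a).}
Fix $\tau(p)<\gamma<1-s$. If $p=\infty$, then $\cS$ is almost diagonal by \eqref{eq:tau}. If $q=p$, then \eqref{eq:tau} shows that the terms with $Q\in\ch_k(P)$ form an operator of norm $O(2^{-k(1-s-\gamma)})$, and we sum over $k$.

In the remaining case, use \eqref{eq:lip} to choose $\tilde p\in(p,\infty)$ with $\tau(\tilde p)<\gamma$. Let $\cB$ be given by Proposition~\ref{prop:reg} with $\varepsilon=\gamma$. By \eqref{eq:reg}, the pairs $Q\subset P$ for which no $S\in\cB$ satisfies $Q\subset S\subset P$ contribute an almost diagonal matrix. For every other pair, let $S$ be the largest such cube, and define $j,k\ge0$ by $S\in\ch_j(P)$ and $Q\in\ch_k(S)$. Then $e_{u_P}(S)\lesssim2^{j\gamma}$.

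Fix $j$ and $k$, so that $Q$ determines $S$ and $S$ determines $P$. For each cube $S$ that occurs, put
\[
h_S=c_P\sum_{Q\in\ch_k(S)}e_{u_P}(Q)\one_Q.
\]
As $u_P$ is a null solution at $S$, we get $(\fint_Sh_S^{\tilde p})^{1/\tilde p}\lesssim2^{(j+k)\gamma}c_P$ from \eqref{eq:tau}. By Lemma~\ref{lem:sparse}, the corresponding part of $\cS c$ has quasi-norm
\[
2^{-(j+k)(1-s)}\Big\|\Big(\sum_Sh_S^q\Big)^{\frac1q}\Big\|_p\lesssim2^{-(j+k)(1-s-\gamma)}\|c^*\|_p.
\]
Since $\|c^*\|_p\le\|c\|_{\f_{p,q}}$, summation over $j$ and $k$ proves (a).

\medskip\noindent\textbf{Step 2: We show (b).}
Suppose that $\tau^*(\rho')+\sigma_\rho<\gamma<s$. We apply H\"older's inequality if $\rho\ge1$, and the embedding $\ell^\rho\subset\ell^1$ if $\rho<1$, to obtain
\begin{align}\label{eq:R}
(\cR c)_P\lesssim\sum_{k\ge0}2^{-k(s-\gamma)}\Big(2^{-kd}\sum_{Q\in\ch_k(P)}c_Q^\rho\Big)^{\frac1\rho}.
\end{align}
With $\rho=p$, this settles the case $q=p$.

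Otherwise, \eqref{eq:lip} allows us to take $\rho<p$, and \eqref{eq:R} gives $(\cR c)_P\lesssim(\fint_P(c^*)^\rho)^{1/\rho}$. Let $\cB$ be the family of Proposition~\ref{prop:reg} for $A^*$ and some $0<\varepsilon<s-\sigma(X)$. Put $\tilde c_S=(\cR c)_S$ for $S\in\cB$ and $\tilde c_S=0$ otherwise. Then
\[
\|\tilde c\|_{\f_{p,q}}\lesssim\|c^*\|_p\le\|c\|_{\f_{p,q}}.
\]
For $p=\infty$ this is the Carleson property, and for $p<\infty$ it follows from Lemma~\ref{lem:sparse} and the maximal theorem.

Now split the sum in $(\cR c)_P$ at the maximal cubes $S\in\cB$ contained in $P$. Estimate \eqref{eq:reg} holds for these cubes and for all $Q$ not contained in one of them. Hence,
\[
(\cR c)_P\lesssim\sum_{Q\subset P}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{d+s-\varepsilon}(c_Q+\tilde c_Q),
\]
and Lemma~\ref{lem:ad} finishes the proof.
\end{proof}

\subsection{The solution operator}
Let $\Pi_0$ be the orthogonal projection of $\L^2$ onto the closure of $\nabla\cC$. For $F\in\L^2$, the Lax--Milgram lemma gives a unique $\Pi F$ in this closure with $\Pi_0A\Pi F=\Pi_0F$. It is the gradient of the solution with zero boundary data. The adjoint $\Pi^*$ is the corresponding operator for $A^*$. We say that $\Pi$ is \emph{bounded on $X$} if $\|\Pi F\|_X\lesssim\|F\|_X$ for all $F\in\L^2_c$. By truncation and lower semicontinuity, the estimate then holds on $\L^2\cap X$.

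\begin{theorem}\label{thm:Pi}
Let $X$ be admissible. Assume that $A$ is $t$-independent or that $X$ is a $\Z$-space. Then $\Pi$ is bounded on $X$ if and only if \eqref{eq:range} holds.
\end{theorem}

We need two lemmata, in which $A$ may depend on $t$. By odd or even reflection, $\Pi_0$ has a kernel of size $|z-z'|^{-d-1}$ away from the diagonal. Together with its $\L^2$-boundedness for touching Whitney boxes, this yields
\begin{align}\label{eq:Pi0}
\ell(Q)^{1-s}\big(\Pi_0(\one_{\bar R}F)\big)_Q\lesssim\Big(\frac{\ell(Q)}{D(Q,R)}\Big)^{1-s}\Big(\frac{\ell(R)}{D(Q,R)}\Big)^{d+s}\ell(R)^{1-s}F_R.
\end{align}
By Lemma~\ref{lem:ad}, summation over $R$ extends $\Pi_0$ to a bounded operator on every admissible space. Put $\Gamma=1+\Pi_0(A-1)$. From $\Pi_0A\Pi=\Pi A\Pi_0=\Pi_0$ and $\Pi_0\Pi=\Pi\Pi_0=\Pi$, we get
\begin{align}\label{eq:Gamma}
\Gamma\Pi=\Pi_0,\qquad\Gamma^{-1}=1-\Pi(A-1)\qquad\text{on }\L^2.
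\end{align}

\begin{lemma}\label{lem:open}
If $\Pi$ is bounded on an admissible space $X$ with parameters $p$ and $s$, then it is bounded on $\Z^{p,\tilde q}(\tilde s)$ for all $0<\tilde q\le\infty$ and all $\tilde s$ in a neighborhood of $s$.
\end{lemma}

\begin{proof}
Fix $0<\delta<\min\{1-s,s-\sigma(X)\}$. For $|\varepsilon|\le\delta$ and $n\ge1$, let $w$ take the value $w_Q=\min\{\max\{\ell(Q),\frac1n\},n\}^\varepsilon$ on $\bar Q$. Then
\[
\Big|\frac{w_Q}{w_R}-1\Big|\le\frac{|\varepsilon|}\delta\Big(\frac{D(Q,R)}{\ell(Q)}\Big)^\delta\Big(\frac{D(Q,R)}{\ell(R)}\Big)^\delta.
\]
By \eqref{eq:Pi0} and Lemma~\ref{lem:ad}, the operator $w\Pi_0w^{-1}-\Pi_0$ has norm $O(|\varepsilon|)$ on $X$, uniformly in $n$. For $F\in\L_c^2$, we have $w\Pi F\in\L^2\cap X$, and \eqref{eq:Gamma} gives
\[
\|w\Pi F\|_X\lesssim\|\Gamma w\Pi F\|_X\lesssim\|w\Pi_0F\|_X+|\varepsilon|\,\|w\Pi F\|_X.
\]
For small $|\varepsilon|$, we absorb the last term and obtain $\|w\Pi F\|_X\lesssim\|wF\|_X$.

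Let $n\to\infty$ and use both signs of $\varepsilon$. It follows that the part of $\Pi$ from the $k$-th to the $j$-th layer has norm $O(2^{-|\varepsilon||j-k|})$, for the quasi-norms with parameters $p$ and $s$. Young's inequality gives the claim for $|\tilde s-s|<|\varepsilon|$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\sigma_p<s<1$. If $\Pi$ is bounded on $\Z^{p,p}(s)$ and $\tau(p)<1$, then $\tau(p)\le1-s$.
\end{lemma}

\begin{proof}
By scaling, let $\ell(P)=1$ and let $u$ be a null solution at $P$ with $e_u(P)=1$. After subtracting a constant in the case (N), we have $\|u\|_{\L^2(P^\sharp)}\lesssim1$. Let $\cF$ be the family of dyadic cubes $Q\subset2P$ with $\ell(Q)\le\frac14$. Their Whitney boxes partition $\Omega=(0,\frac14]\times2P$. We apply \eqref{eq:tau} in the maximal cubes of $\cF$ and find $\gamma<1$ with
\begin{align}\label{eq:apriori}
\Big\|\sum_{Q\in\cF\cap\square_{-k}}\ell(Q)e_u(Q)\one_Q\Big\|_p\lesssim2^{-k(1-\gamma)}.
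\end{align}
Let $\eta$ be smooth, equal to $1$ on $(0,\frac18]\times\frac32P$, and zero on $\IR^{d+1}_+\setminus\Omega$. For $\varphi\in\cC$, the equation gives
\[
\iint A\nabla(\eta u)\cdot\nabla\varphi=\iint A(u\otimes\nabla\eta)\cdot\nabla\varphi+\iint h\cdot\varphi,
\]
where $h\cdot\varphi=-A\nabla u\cdot(\varphi\otimes\nabla\eta)$. Note that $|h|\lesssim|\nabla u|\one_\Omega$, and that $\iint h=0$ in the case (N).

\medskip\noindent\textbf{Step 1: We write $h$ as a divergence.}
Let $\langle\varphi\rangle_Q$ be the mean of $\varphi$ on $\bar Q$. Let $Q^+$ be the parent of $Q$, with the convention $\langle\varphi\rangle_{Q^+}=0$ if $\ell(Q)=\frac14$. Then
\[
\varphi\one_\Omega=\sum_{Q\in\cF}(\varphi-\langle\varphi\rangle_Q)\one_{\bar Q}+\sum_{Q\in\cF}(\langle\varphi\rangle_Q-\langle\varphi\rangle_{Q^+})\one_{\widehat Q}.
\]
In the case (N), we may first subtract the mean of $\varphi$ on $\Omega$. In both cases, we then have $|\langle\varphi\rangle_Q|\lesssim\iint_\Omega|\nabla\varphi|$ if $\ell(Q)=\frac14$. To all other terms we apply Poincar\'e's inequality on $\bar Q$ or on its union with the Whitney box of $Q^+$. This leads to
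\[
\Big|\iint h\cdot\varphi\Big|\lesssim\sum_{Q\in\cF}|\bar Q|\big(1+\ell(Q)e_u(Q)\big)(\nabla\varphi)_Q.
\]
By the Hahn--Banach theorem, there is $G$, supported in $\Omega$, with $G_Q\lesssim1+\ell(Q)e_u(Q)$ and $\iint h\cdot\varphi=\iint G\cdot\nabla\varphi$ for all $\varphi\in\cC$. In particular, $G\in\L^2$ and
\[
\nabla(\eta u)=\Pi F,\qquad F\coloneqq A(u\otimes\nabla\eta)+G.
\]

\medskip\noindent\textbf{Step 2: Conclusion.}
Poincar\'e's inequality for $u$ along the ancestors of $Q\in\cF$ shows
\[
F_Q\lesssim1+\sum_{R\in\cF,\,R\supset Q}\ell(R)e_u(R).
\]
By \eqref{eq:apriori} and $s<1$, we get $\|F\|_{\Z^{p,p}(s)}\lesssim1$, and therefore $\|\nabla(\eta u)\|_{\Z^{p,p}(s)}\lesssim1$.

The inequalities of Caccioppoli and Sobolev--Poincar\'e give a weak reverse H\"older inequality for $\nabla u$ up to the boundary. As always, its right-hand exponent can be lowered to $1$. Hence, for $Q\subset P$ with $\ell(Q)\le2^{-5}$,
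\[
e_u(Q)\lesssim\fint_{(0,4\ell(Q))\times5Q}|\nabla u|\lesssim\sum_R\Big(\frac{\ell(R)}{\ell(Q)}\Big)^{d+1}\big(\nabla(\eta u)\big)_R,
\]
where we sum over all $R$ such that $\bar R$ meets the domain of integration. By Lemma~\ref{lem:ad}, the numbers $\ell(Q)^{1-s}e_u(Q)$ for these $Q$ form a sequence of bounded $\mathrm b_{p,p}$-quasi-norm. This is \eqref{eq:tau} with exponent $1-s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pi}]
\textbf{Step 1: Sufficiency.}
By Lemma~\ref{lem:open}, the $\Z$-spaces are reduced to $\T^{p,p}(s)$. So we may assume that Proposition~\ref{prop:mol} applies to $X$. Let $F\in\L^2_c$ and $c_Q=\ell(Q)^{1-s}F_Q$. For cubes of equal size, write $P\sim P'$ if $P'\subset3P$, and put
\[
\Pi^{(j)}=\sum_{P,P'\in\square_j,\ P\sim P'}\one_{\widehat P}\,\Pi\,\one_{\widehat{P'}}.
\]
On a given Whitney box, $\Pi^{(j)}F$ vanishes for very negative $j$ and equals $\Pi F$ for large $j$. Thus, $\Pi F=\sum_j(\Pi^{(j)}-\Pi^{(j-1)})F$.

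Partition $\widehat P$ into \emph{pieces} of two types: $E=\bar S$ with $S\in\ch_0(P)\cup\ch_1(P)$, and $E=\widehat S$ with $S\in\ch_2(P)$. Put $E^\sharp=E$ for the first type and $E^\sharp=S^\sharp$ for the second. Then $\Pi^{(j)}-\Pi^{(j-1)}$ is the sum of the operators $\one_E\Pi\one_{E'}$ over pieces $E,E'$ of cubes $P\sim P'$ in $\square_j$, where we omit the pairs with $E\subset\widehat{P_1}$ and $E'\subset\widehat{P_1'}$ for children $P_1\sim P_1'$. For the remaining pairs,
\begin{align}\label{eq:sep}
E^\sharp\cap E'^\sharp=\emptyset\quad\text{if $E$ or $E'$ is of the second type.}
\end{align}
Indeed, if one piece is $\bar P$ or $\bar P'$, the two sets are separated by $\{t=\ell(P)/2\}$. Otherwise, the children have distance at least $\ell(P)/2$ in one coordinate, while each piece is enlarged sideways by at most $\ell(P)/4$.

Fix such a pair, with associated cubes $S,S'$, and let $\nabla u=\Pi(\one_{E'}F)$. We claim that
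\begin{align}\label{eq:piece}
\ell(S)^{1-s}\Big(\fint_{E^\sharp}|\nabla u|^2\Big)^{\frac12}\lesssim(c+\cR c)_{S'}.
\end{align}
If $E'$ is of the first type, this follows from the $\L^2$-boundedness of $\Pi$. Otherwise, test with $G$ supported in $E^\sharp$ such that $\fint_{E^\sharp}|G|^2=1$. By \eqref{eq:sep}, we have $\Pi^*G=\nabla v$, where $v$ is a null solution for $A^*$ at $S'$ with $e_v(S')\lesssim1$. Therefore,
\[
\Big|\iint\nabla u\cdot G\Big|=\Big|\iint_{E'}F\cdot\nabla v\Big|\lesssim\sum_{Q\subset S'}|\bar Q|F_Q\,e_v(Q)\lesssim\ell(S')^{d+s}(\cR c)_{S'},
\]
which proves \eqref{eq:piece}.

If $E$ is of the second type, then $u$ is a null solution at $S$ by \eqref{eq:sep}, and $(\nabla u)_Q\lesssim e_u(Q)$ for $Q\subset S$. Each $S$ occurs in a bounded number of pairs, and always $\ell(S)\simeq\ell(S')\simeq D(S,S')$. Consequently, $(\ell(Q)^{1-s}(\Pi F)_Q)_Q$ is dominated by a bounded number of sequences of the form $(1+\cS)\mathcal N(c+\cR c)$, with $\mathcal N$ almost diagonal. Proposition~\ref{prop:mol} yields $\|\Pi F\|_X\lesssim\|F\|_X$.

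\medskip\noindent\textbf{Step 2: Necessity.}
By Lemma~\ref{lem:open}, $\Pi$ is bounded on $\Z^{p,p}(s)$. Let $(\frac1{p_\theta},s_\theta)$, $0\le\theta\le1$, be the segment from $(\frac12,\frac12)$ to $(\frac1p,s)$. By complex interpolation \cite[Prop.~3.6]{H}, $\Pi$ is bounded on all the admissible spaces $\Z^{p_\theta,p_\theta}(s_\theta)$. By \eqref{eq:lip}, the function $\theta\mapsto\tau(p_\theta)+s_\theta-1$ is continuous and non-positive at $0$. Wherever it is non-positive, it is negative, since Lemma~\ref{lem:open} allows us to use Lemma~\ref{lem:local} with some $\tilde s>s_\theta$. Hence, it is negative at $\theta=1$, that is, $s<1-\tau(p)$.

If $p\ge1$, then $\Pi^*$ is bounded on $\Z^{p',p'}(1-s)$ by duality, and the same argument gives $\tau^*(p')<s$. If $p<1$, then $\Z^{p,p}(s)\hookrightarrow\Z^{1,1}(s_1)$, and both quasi-norms agree on functions supported in one Whitney box. By the triangle inequality, $\Pi$ is bounded on $\Z^{1,1}(s_1)$. The previous case gives $\tau^*(\infty)<s_1=s-\sigma_p$.
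\end{proof}

\section{Well-posedness and characterizations}\label{sec:app}

In this section, we prove the remaining results from the introduction.

\subsection{Boundary value problems}
Every Schwartz function is the difference of two with non-zero integral. Hence, the upper bounds for $\Phi_t*f$ in \eqref{eq:char} hold for all Schwartz functions $\Phi$. In particular, the fields
\[
\nabla_{t,x}e^{t^2\Delta}f\qquad\text{and}\qquad H_g\coloneqq\big(-e^{t^2\Delta}g,\ 2t\nabla_xe^{t^2\Delta}g\big)
\]
are controlled in $X$ by the norms of the boundary data $\nabla f$ and $g$. As $H_g$ is divergence free,
\begin{align}\label{eq:Hg}
\langle g,\varphi|_{t=0}\rangle=\iint H_g\cdot\nabla\varphi.
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly, (ii) implies (i). If (i) holds, then $\Pi$ is bounded on the space in question, and Theorem~\ref{thm:Pi} gives (iii). Assume (iii). Subtracting $e^{t^2\Delta}f$ from $u$, or adding $H_g$ to $F$, reduces matters to zero boundary data. This reduction respects compatibility.

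\medskip\noindent\textbf{Step 1: Existence.}
Let $F_n$ be the restrictions of $F\in X$ to an exhausting sequence of compact sets. By Theorem~\ref{thm:Pi}, $\|\Pi F_n\|_X\lesssim\|F\|_X$. A subsequence converges weakly in $\L^2_{\mathrm{loc}}$ and, by \eqref{eq:L1}, weakly in $\L^1$ on bounded sets. The equation and the boundary condition pass to the limit, and so does the estimate. If $F\in\L^2$, then the limit is $\Pi F$.

\medskip\noindent\textbf{Step 2: Uniqueness.}
By \eqref{eq:emb}, it suffices to work in $Y=\Z^{p_1,\infty}(s_1)$. Condition \eqref{eq:range} also holds for $(p_1,s_1)$, by \eqref{eq:lip}. So Theorem~\ref{thm:Pi} shows that $\Pi^*$ is bounded on $Y'\coloneqq\Z^{p_1',1}(1-s_1)$.

For $A=1$, a solution with zero data extends by reflection to a harmonic function on $\IR^{d+1}$. By \eqref{eq:L1}, the mean of $|\nabla u|$ over large balls tends to zero, so $\nabla u=0$. By Step~1, the gradient of the solution with source $F\in Y$ is therefore $\Pi_0F$.

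For general $A$, a solution with zero data and $G=\nabla u\in Y$ solves the problem for the Laplacian with source $(1-A)G$. This means $\Gamma G=0$. For $K\in\L^2_c$, put $\tilde K=K-(A^*-1)\Pi^*K\in Y'\cap\L^2$. Then $\Gamma^*\tilde K=K$ by \eqref{eq:Gamma}, and
\[
\iint G\cdot K=\iint G\cdot\Gamma^*\tilde K=\iint\Gamma G\cdot\tilde K=0.
\]
The second equality is justified because the double sum over Whitney boxes converges absolutely, by \eqref{eq:Pi0}. Hence, $G=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
Both $\tau(p)$ and $\tau^*(p')+\sigma_p$ are convex and continuous in $\frac1p$, see \eqref{eq:lip}. The point $(\frac12,\frac12)$ satisfies \eqref{eq:range} by Theorem~\ref{thm:Pi}.

For (a), let $\ell(P)=1$. A null solution extends by odd or even reflection to a solution in $(-2,2)\times3P$. Caccioppoli's inequality for difference quotients in $t$ bounds $\partial_t\nabla u$ in $\L^2((-1,1)\times2P)$. Thus, $\|\nabla u(t,\cdot)\|_{\L^2(2P)}\lesssim e_u(P)$ for $0<t<1$. This gives
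\begin{align}\label{eq:block}
\tau(2)=\tau^*(2)=0,
\end{align}
and (a) follows from \eqref{eq:lip}.

For (b), let $G$ be the Green function with the indicated pole. It is a null solution at $P$. The standard estimates for real equations \cite[Sec.~1]{KKPT} give $e_G(Q)\simeq\omega_P^*(Q)/|Q|$ for $Q\subset P$ and $\omega_P^*(P)\simeq1$. By local boundedness and the comparison principle, every null solution $u$ with $e_u(P)=e_G(P)$ satisfies $|u|\lesssim G$ on $(0,\ell(P))\times2P$. So \eqref{eq:cacc} and the doubling property of $\omega^*_P$ yield $e_u(Q)\lesssim e_G(Q)$. This proves the formula for $\tau$, which implies $\tau(1)=0$. Boundary H\"older continuity gives $\tau(\infty)<1$. By convexity, $\tau(p)<1-\frac1p$ and likewise $\tau^*(p')<\frac1p$ for $1<p<\infty$.
\end{proof}

\subsection{Semigroup characterizations}

\begin{proof}[Proof of Theorem~\ref{thm:GW}]
Put $s=1+\beta$, $X=\T^{p,q}(s)$ and $w(t,\cdot)=e^{-t^2L}f$. The last assertion follows from the first and \eqref{eq:block}.

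\medskip\noindent\textbf{Step 1: We show $\|w\|_X\lesssim\|f\|_{\dot\F^\beta_{p,q}}$.}
Let $\ell(P)=1$ and let $h\in\L^2(\bar P)$ have norm one. Then
\[
\iint w\cdot h=\langle f,v\rangle,\qquad v\coloneqq\int_{1/2}^1e^{-t^2L^*}h(t,\cdot)\,\d t.
\]
For $z$ in a complex neighborhood of $[\frac14,1]$, the operators $e^{-zL^*}$ and $\nabla e^{-zL^*}$ map $\L^2(E)$ to $\L^2(E')$ with norm $O(e^{-\vartheta\dist(E,E')^2})$ for some $\vartheta>0$. These are the Gaffney estimates, see \cite[Ch.~2]{Aus}. By Cauchy's formula,
\[
\|(L^*)^nv\|_{\W^{1,2}(3P')}\le C^{n+1}n!\,e^{-\vartheta\dist(P,3P')^2}\qquad(P'\in\square_0,\ n\ge0).
\]
Thus, the series $V(t,\cdot)=\sum_{n\ge0}\frac{t^{2n}}{(2n)!}(L^*)^nv$ converges, with $\partial_t^2V=L^*V$ and $\partial_tV(0,\cdot)=0$. So $V$ is a Neumann null solution for $A^*$ at every $P'\in\square_0$, and $\|V\|_{\W^{1,2}(P'^\sharp)}\lesssim e^{-\vartheta\dist(P,3P')^2}$.

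Let $\chi(t)$ be smooth, equal to $1$ for $t\le\frac12$ and to $0$ for $t\ge1$. Since $f\in\L^2$, we may use \eqref{eq:Hg} with $g=f$ and $\varphi=\chi V$. With $c_Q=\ell(Q)^{1-s}(H_f)_Q$, this gives
\[
\ell(P)^{1-s}w_P\lesssim\sum_{\ell(P')=\ell(P)}e^{-\vartheta\dist(P,3P')^2/\ell(P)^2}(c+\cR c)_{P'}.
\]
By scaling, this holds for all $P\in\square$. Lemma~\ref{lem:ad} and Proposition~\ref{prop:mol}(b) imply $\|w\|_X\lesssim\|H_f\|_X\lesssim\|f\|_{\dot\F^\beta_{p,q}}$.

\medskip\noindent\textbf{Step 2: We show the converse.}
Let $\Phi$ be smooth, supported in the unit ball, and of integral one. Convolve the identity
\[
f=w(t',\cdot)-\Div\int_0^{t'}2\rho\,a\nabla_xw(\rho,\cdot)\,\d\rho
\]
with $\Phi_t$ and average over $t'\in(\frac{\ell(P)}2,\ell(P))$. For $(t,x)\in\bar P$, we obtain
\[
|\Phi_t*f(x)|\lesssim\sum_{Q\subset3P,\ \ell(Q)\le\ell(P)}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{d+1}\big(w_Q+\ell(Q)(\nabla_xw)_Q\big).
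\]
By the parabolic Caccioppoli inequality, $\ell(Q)(\nabla_xw)_Q\lesssim\sum_Rw_R$, where $\bar R$ runs over the Whitney boxes touching $\bar Q$. Lemma~\ref{lem:ad} gives $\|\Phi_t*f\|_X\lesssim\|w\|_X$, and \eqref{eq:char} concludes the proof.
\end{proof}

\subsection{A counterexample}
We place copies of Meyers' singular solution \cite{Mey} at many independent scales. Independent scales were used to detect the parameter $q$ by Christ and Seeger \cite{CS}.

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
We show that $\Pi$ is unbounded on $X=\T^{2,q}(\frac12)$. Our matrix will be symmetric, so by duality \cite[Prop.~3.5]{H} we may assume $q>2$. Then $\L^2\hookrightarrow X$.

\medskip\noindent\textbf{Step 1: The building block.}
Let $\alpha=\frac12-\frac1q$ and use polar coordinates $(x-\frac12,t)=r(\cos\theta,\sin\theta)$. Put
\[
A_0=e_r\otimes e_r+\alpha^2e_\theta\otimes e_\theta,\qquad u=r^\alpha\sin\theta,\qquad v=\alpha r^\alpha\cos\theta.
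\]
Then $A_0\nabla u=\nabla^\perp v$ and $|\nabla u|\simeq r^{\alpha-1}$. Let $\eta$ be smooth, equal to $1$ for $r\le\frac18$ and to $0$ for $r\ge\frac14$. For a small dyadic number $\delta$, let $\chi(t)$ vanish for $t\le\delta$ and equal $1$ for $t\ge2\delta$, with $|\chi'|\lesssim\delta^{-1}$. Define
\[
U=\chi\eta u,\qquad F^0=A_0\nabla(\eta u)-\nabla^\perp(\eta v),\qquad F^1=A_0\nabla\big((\chi-1)\eta u\big).
\]
The field $A_0\nabla U-F^0-F^1$ is divergence free. Moreover, $|F^0|\lesssim1$ and $|F^1|\lesssim r^{\alpha-1}\one_{\{t<2\delta,\,r<1/4\}}$, so $\|F^1\|_2\to0$ as $\delta\to0$.

\medskip\noindent\textbf{Step 2: Superposition.}
For a function $\Psi$ on $(0,\infty)\times[0,1)$, write $\Psi_j(t,x)=\Psi(\delta^{-j}t,\{\delta^{-j}x\})\one_{[0,1)}(x)$, where $\{\cdot\}$ is the fractional part. Let $A=(A_0)_j$ on $(\delta^{j+1},\delta^j]\times[0,1)$ for $0\le j<n$, and $A=1$ elsewhere. As $U_j$ lives in the $j$-th of these strips, we have $\Pi F=\nabla W$ for
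\[
W=\sum_{j<n}\delta^{j/2}U_j,\qquad F=\sum_{j<n}\delta^{-j/2}(F^0+F^1)_j.
\]
The terms with $F^0$ contribute at most $C\sum_{j<n,\,\delta^j\ge\ell(Q)}(\ell(Q)/\delta^j)^{1/2}$ to $\ell(Q)^{1/2}F_Q$. By Young's inequality,
\[
\|F\|_X\lesssim n^{\frac1q}+n\|F^1\|_2.
\]
For $m\ge4$ and $x\in[0,1)$, put
\[
\psi(x)=\sum_{Q\ni x,\ 2^{-m}\le\ell(Q)\le1}\Big(\ell(Q)^{\frac12}\big(\nabla(\eta u)\big)_Q\Big)^q.
\]
Each interval $[\frac12,\frac12+2^{-k})$ with $4\le k\le m$ contributes an amount comparable to $1$ to $\int_0^1\psi$. So $\int_0^1\psi\gtrsim m$. If $\delta\le2^{-m-2}$, then
\[
\|\nabla W\|_X\ge\Big\|\Big(\sum_{j<n}\psi(\{\delta^{-j}x\})\Big)^{\frac1q}\Big\|_{\L^2(0,1)}.
\]
The summands depend on disjoint blocks of binary digits. Hence, they are independent, and their common law does not depend on $\delta$. By the law of large numbers, $\|\nabla W\|_X\gtrsim(mn)^{1/q}$ for some $n=n(m)$. Finally, choose $\delta$ so small that $n\|F^1\|_2\le1$. Then $\|\Pi F\|_X\gtrsim m^{1/q}\|F\|_X$.

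The construction only involves $A$ over $[0,1)$. Carrying it out over $[m,m+1)$ for every $m\ge4$ gives a single matrix for which $\Pi$ is unbounded on $X$.
\end{proof}

\end{document}
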